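\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\weak}{{\rm weak}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esslim}{ess\,lim}

\title[Localised blow-up rates in NSE with curved boundary]{Localised blow-up rates for the critical norm in the Navier-Stokes equations with curved boundary}
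\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(x^*,T^*)$ be a singular point of a suitable weak solution $v$, either in the interior or on a $C^2$ portion of no-slip boundary. We prove that
\begin{equation*}
\norm{v(\cdot,t)}_{L_3(\Omega\cap B(x^*,(T^*-t)^{1/4}))}\geq \Big(\log\log\frac{1}{T^*-t}\Big)^{c}
\end{equation*}
outside a set of times of logarithmic density zero. If the centre of the ball may move, the radius can be reduced to any increasing unbounded multiple of $\sqrt{T^*-t}$, at a correspondingly slower rate. For Type~I singularities, the integral of $|v|^3$ over $\Omega\cap B(x^*,K\sqrt{T^*-t})$ is at least a constant times $\log K$, at every late time. We also obtain a quantitative local regularity criterion from finitely many time slices and the blow-up of a supercritical Orlicz norm. The proofs use local energy estimates up to the boundary and a Carleman inequality in a large ball.
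\end{abstract}
\maketitle

\textit{Keywords}: Navier-Stokes equations, critical norms, boundary regularity, Carleman inequalities

\tableofcontents

\section{Introduction}

This paper concerns the growth of the critical norm near a singularity of the Navier-Stokes equations, which may lie in the interior or on a curved wall. Escauriaza, Seregin, and {\v S}ver{\'a}k~\cite{ESS} proved that the $L_3$ norm is unbounded in every neighbourhood of an interior singular point. Their theorem was extended to flat and curved boundaries in~\cite{Ser05,MS}. Seregin~\cite{Ser12} showed that the global $L_3$ norm has an infinite limit at the blow-up time; see~\cite{BS} for the half-space. Albritton and Barker~\cite[Theorem~1.1]{AB} localised this up to a $C^2$ boundary: if $(x^*,T^*)$ is singular and $v$ is bounded on $\Omega\times]0,t[$ for each $t<T^*$, then
\begin{equation}\label{eq:AB}
\lim_{t\to T^*_-}\norm{v(\cdot,t)}_{L_3(\Omega\cap B(x^*,R))}=\infty\quad\text{for all }R>0 .
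\end{equation}
They asked whether $R$ may be taken comparable to $\sqrt{T^*-t}$.

The first rate is due to Tao~\cite{Tao}: in $\R^3$, the $L_3$ norm exceeds a power of $\log\log\log\frac1{T^*-t}$ along some sequence of times. Barker~\cite{Bar} proved this in fixed interior balls. Palasek~\cite{Pal} studied the removal of one logarithm under axisymmetry, and very recently Liu and Meng~\cite{LM} removed it for all classical solutions in $\R^3$. Their bound concerns the global norm, again along some sequence of times. To our knowledge, no rate is known at a no-slip boundary, and~\eqref{eq:AB} is not known for any prescribed shrinking radius without a Type~I assumption. We therefore ask:
\begin{center}
\textbf{Q}. How fast, at which times, and in how small a ball must the $L_3$ norm blow up?
\end{center}

Throughout, $\Omega\subset\R^3$ is a bounded $C^2$ domain, $\Gamma\subset\p\Omega$ is relatively open, and $\Omega_{x,r}=\Omega\cap B(x,r)$. We let $(v,q)$ be a boundary suitable weak solution in $\Omega\times]0,T^*[$ vanishing on $\Gamma$ (Definition~\ref{def:sws}), and $z^*=(x^*,T^*)$ with $x^*\in\Omega\cup\Gamma$. Solutions in $\R^3$ are included by restriction to a ball. We call $E\subset]0,T^*[$ \emph{sparse} if
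\begin{equation*}
\int_{E\cap]0,t[}\frac{ds}{T^*-s}=o\Big(\log\frac1{T^*-t}\Big)\quad\text{as }t\to T^*_- .
\end{equation*}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Suppose that $z^*$ is a singular point of $v$, and let $R>0$.
\begin{enumerate}[(i)]
\item We have $\esslim_{t\to T^*_-}\norm{v(\cdot,t)}_{L_3(\Omega_{x^*,R})}=\infty$.
\item For all $t$ outside a sparse set,
\begin{equation*}
\norm{v(\cdot,t)}_{L_3(\Omega\cap B(x^*,(T^*-t)^{1/4}))}\geq\Big(\log\log\frac1{T^*-t}\Big)^c .
\end{equation*}
\item Let $K(t)\leq (T^*-t)^{-1/4}$ be non-decreasing and tend to infinity as $t\to T^*_-$. For all $t$ outside a sparse set,
\begin{equation*}
\sup_{|x-x^*|<R}\norm{v(\cdot,t)}_{L_3(\Omega\cap B(x,K(t)\sqrt{T^*-t}))}\geq\big(\log\log K(t)\big)^c .
\end{equation*}
\end{enumerate}
\end{theorem}

Singularities before $T^*$ are allowed. Under the boundedness assumption of~\cite{AB}, the norm in~(i) is continuous in time for small $R$, so~(i) contains~\eqref{eq:AB}. Part~(ii) strengthens~\cite{Bar,LM} even in the absence of boundary. Its proof shows that only $O(\sqrt J)$ of the first $J$ dyadic intervals before $T^*$ are exceptional.

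For Type~I singularities we obtain a single logarithm, with a fixed centre and no exceptional times. Below, $C_*$ is an absolute constant and $M_0$ depends only on $\Omega$.

\begin{theorem}[Type I singularities]\label{thm:typeI}
Suppose that $z^*$ is singular and that, for some $R>0$ and $M\geq M_0$, one of the two bounds
\begin{equation}\label{eq:typeI}
\sqrt{T^*-t}\,\norm{v(\cdot,t)}_{L_\infty(\Omega_{x^*,R})}\leq M,\qquad \norm{v(\cdot,t)}_{L_3^\weak(\Omega_{x^*,R})}\leq M
\end{equation}
holds throughout an interval $]T^*-\delta,T^*[$. Then there is $r_1>0$ such that
\begin{equation}\label{eq:log}
\int_{\Omega_{x^*,r}}|v(x,t)|^3\,dx\geq\exp(-M^{C_*})\log\frac{r}{\sqrt{T^*-t}}\quad\text{whenever } M^{C_*}\sqrt{T^*-t}\leq r\leq r_1 .
\end{equation}
\end{theorem}

Barker and Prange~\cite{BP21} proved such an estimate in $\R^3$ under a global $L_3^\weak$ bound, with the constant $\exp(-\exp(M^{C}))$. Under the first bound in~\eqref{eq:typeI}, the logarithmic rate appears to be new even in $\R^3$.

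Any solution with $|v|\leq M/(|x-x^*|+\sqrt{T^*-t})$ satisfies the reverse of~\eqref{eq:log}, up to the constant. If a singularity of this kind exists, then the rate in Theorem~\ref{thm:typeI} is optimal, the condition $K\to\infty$ in Theorem~\ref{thm:main} is necessary, and~\eqref{eq:AB} fails for $R\sim\sqrt{T^*-t}$. Type~I blow-up with a discretely self-similar profile has been announced by Alp{\"o}ge and Buckmaster (see the account in~\cite[Section~1.4]{Gev}). We make no use of that announcement.

One would like to have~\eqref{eq:log} for \emph{every} singularity, and we do not prove this. Without~\eqref{eq:typeI}, we lose a logarithm and a sparse set of times, and below the radius $(T^*-t)^{1/4}$ we must let the centre move. We do not know whether these losses are necessary. \\

The same argument gives a quantitative regularity criterion. Fix $0<R_0\leq r_\Omega$, where $r_\Omega$ is a length depending on $\Omega$ (see Section~\ref{sec:setting}), such that $R_0^2<T^*$, $\overline{\Omega_{x^*,R_0}}\subset\Omega\cup\Gamma$, and $B(x^*,R_0)\subset\Omega$ if $x^*\in\Omega$. With norms taken over $Q(z^*,R_0)$, set
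\begin{equation*}
\cE=\norm{v}_{L_{2,\infty}}^2+\norm{\nabla v}_{L_2}^2+\norm{q}_{L_{\frac95,\frac32}}<\infty .
\end{equation*}
A time is \emph{admissible} if it is a Lebesgue point of $t\mapsto v(\cdot,t)$ in $W^1_2$, locally in $\Omega\cup\Gamma$. Almost every time is admissible.

\begin{theorem}[Regularity from time slices]\label{thm:slices}
Let $M\geq\max(M_0,\cE/R_0)$ and $n\geq\exp(M^{C_*})$. Suppose that $t_1,\dots,t_n\in]T^*-R_0^2,T^*[$ are admissible, $T^*-t_{j+1}\leq (T^*-t_j)/2$, and
\begin{equation*}
\norm{v(\cdot,t_j)}_{L_3(\Omega_{x^*,R_0})}\leq M\quad\text{for } j=1,\dots,n .
\end{equation*}
Then $|v|\leq M^{C_*}/\sqrt{T^*-t_n}$ on $Q(z^*,M^{-C_*}\sqrt{T^*-t_n})$.
\end{theorem}

A global criterion of this type in $\R^3$ is in~\cite{BP21}. The local one was posed as an open problem in~\cite{Bar}, and Theorem~\ref{thm:slices} answers it with a bound that also depends on $\cE$. If the $L_3$ bound holds at all times, we may take $T^*-t_j\sim4^{-j}R_0^2$. This gives $|v|\leq R_0^{-1}\exp\exp(M^{C})$ near $z^*$, a local version of the estimate of~\cite{LM} that is valid up to the boundary.

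Our proofs use only the energy of the part of $v$ above the level $(T^*-t)^{-1/2}$, not its $L_3$ norm. This has a supercritical consequence.

\begin{corollary}\label{cor:orlicz}
If $z^*$ is singular, then, as $t\to T^*_-$ outside a sparse set,
\begin{equation*}
\int_{\Omega\cap B(x^*,(T^*-t)^{1/4})}\frac{|v(x,t)|^3}{(\log\log(e^e+|v(x,t)|))^{c}}\,dx\to\infty .
\end{equation*}
\end{corollary}

In particular, the norm of $L^3(\log\log\log L)^{-c}$ is unbounded, as Tao~\cite{Tao} conjectured. This was previously known with four logarithms, by Barker and Prange~\cite{BPmild} in $\R^3$ and by Barker and Popkin~\cite{BPop} in interior balls. \\

We follow Tao's scheme of summing lower bounds over many scales. The main step, Proposition~\ref{pro:trace}, shows that a bound at one time $t$ forces the singularity to leave a trace of size $\exp(-M^{C})$ at the scale $\sqrt{T^*-t}$. The proof has two parts.

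First, we propagate scaled local energies forward from that time, in place of the truncation used in~\cite{AB,Bar}. In the interior, this method is due to Kang, Miura, and Tsai~\cite{KMT}. It tolerates quadratic growth of the local energy, as in~\cite{BKT,FDLR}, which explains the exponent $1/4$. Near the wall we split the pressure as in~\cite{SSS} and treat the initial layer with a time weight.

Second, we slide a large ball, in which the solution is regular, until it touches a point of concentration. We then prove quantitative backward uniqueness in that ball. The ball plays the role of the annuli in~\cite{Tao} and the slabs in~\cite{LM}. As in~\cite{LM}, it lies at polynomial distance, and its regularity must persist for a margin of time before the concentration. Unlike a slab, it is bounded and can be kept off the wall, so no boundary condition for the vorticity is needed.

Section~\ref{sec:energy} contains the energy estimates, Section~\ref{sec:trace} the main step, and Section~\ref{sec:proofs} the proofs of the theorems. The linear estimates are in Appendices~\ref{app:stokes} and~\ref{app:carleman}.

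\subsubsection*{Notation}
For $z=(x,t)$, we write $Q(z,r)=\Omega_{x,r}\times]t-r^2,t[$. The point $z$ is \emph{singular} if $v$ is essentially unbounded on every $Q(z,r)$. The mean of $f$ over $\Omega_{x,r}$ is $[f]_{x,r}$. In $L_{m,l}$ and $W^{2,1}_{m,l}$, the first lower index refers to space and the second to time. For a time interval $I=]0,S[$, we set
\begin{equation*}
\norm{f}_{m;G}=\norm{t^{\frac18}f}_{L_{m,\frac32}(G\times I)} .
\end{equation*}
Generic constants $c,C$ may depend on $\Omega$, but are invariant under its translations, rotations, and dilations. We write $C(v)$ when they also depend on the solution and on fixed radii. The exponents in $M^{O(1)}$ are absolute, and $M\geq M_0(\Omega)$ is large.

\section{Local energy estimates}\label{sec:energy}

\subsection{Setting and known results}\label{sec:setting}

\begin{definition}\label{def:sws}
The pair $(v,q)$ is a \emph{boundary suitable weak solution} in $\Omega\times]0,T^*[$ vanishing on $\Gamma$ if the following hold.
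\begin{enumerate}
\item On $\Omega'\times]T',T^*[$, whenever $\overline{\Omega'}\subset\Omega\cup\Gamma$ and $T'>0$,
\begin{equation*}
v\in L_{2,\infty}\cap W^{1,0}_2\cap W^{2,1}_{\frac98,\frac32},\qquad q\in W^{1,0}_{\frac98,\frac32}.
\end{equation*}
\item $\p_tv-\Delta v+v\cdot\nabla v+\nabla q=0$, $\div v=0$, and $v|_\Gamma=0$.
\item For all non-negative $\zeta\in C_0^\infty((\Omega\cup\Gamma)\times]0,T^*])$ and almost every $t$,
\begin{equation*}
\int_\Omega\zeta|v(x,t)|^2+2\int_0^t\!\!\int_\Omega\zeta|\nabla v|^2\leq\int_0^t\!\!\int_\Omega|v|^2(\p_t+\Delta)\zeta+(|v|^2+2q)v\cdot\nabla\zeta .
\end{equation*}
\end{enumerate}
\end{definition}

This is the class of~\cite{SSS} and~\cite[Section~2]{AB}. We choose the representative that is continuous in time with values in $L_{9/8}(\Omega')$. At an admissible time, $v$ belongs locally to $W^1_2$ and vanishes on $\Gamma$, and the local energy inequality may be started there.

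Choose $r_\Omega$ so that, within distance $4r_\Omega$ of any boundary point, $\Omega$ is the region above a graph over the tangent plane with second derivatives bounded by $1/(100r_\Omega)$. For $x\in\overline\Omega$ and $r\leq r_\Omega$, the domain $\Omega_{x,r}$ is then star-shaped with respect to a ball of radius $r/8$. Hence the Sobolev and Poincar{\'e} inequalities hold there with uniform constants. We use the following results, decreasing $r_\Omega$ if necessary.

\begin{enumerate}[(F1)]
\item \emph{Maximal regularity} \cite{GS,Fro}. For $1<m<\infty$ and $f\in L_{m,\frac32}(\Omega\times I)$, the Stokes system with force $f$ and zero initial and boundary data has a unique strong solution $(w,\nabla\pi)$. The $L_{m,\frac32}$ norms of $\p_tw$, $\nabla^2w$, and $\nabla\pi$ are at most $C_m\norm{f}_{L_{m,\frac32}}$, uniformly in $I$. The same holds in the weighted norm $\norm{\cdot}_{m;\Omega}$, by~\cite{PS}.
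\item \emph{Bogovskii's operator} \cite[Section~III.3]{Gal}. On a domain of unit size that is star-shaped with respect to a ball of comparable size, there is an integral operator $\cB$, with kernel $O(|x-y|^{-2})$, such that $\div\cB g=g$ when $g$ has mean zero. On such $g$, it is bounded from $L_m$ to $\mathring W^1_m$ and from $\mathring W^1_m$ to $\mathring W^2_m$. Also $\norm{\cB\div G}_{L_m}\leq C\norm{G}_{L_m}$ for $G\in\mathring W^1_m$. A right inverse of $\div$, bounded from mean-zero $L_2$ to $\mathring W^1_2$, also exists on uniformly Lipschitz shells and half-shells.
\item \emph{$\epsilon$-regularity} \cite{CKN,NRS,SSS}. There are $\epsilon_*>0$ and $K_*\geq1$ with the following property. Let $z=(x,t)$ and $K_*\rho\leq r_\Omega$, with $x\in\Gamma$ or $B(x,K_*\rho)\subset\Omega$. If, for some function $c(t)$,
\begin{equation*}
\int_{Q(z,K_*\rho)}|v|^3+|q-c(t)|^{\frac32}\leq\epsilon_*\rho^2,
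\end{equation*}
then $\rho|v|\leq1$ on $Q(z,\rho)$. In the interior case, $\sum_{j\leq4}\rho^{1+j}|\nabla^jv|\leq1$ there.
\item \emph{Partial regularity} \cite{CKN,SSS}. The singular set in $(\Omega\cup\Gamma)\times]0,T^*]$ has zero one-dimensional parabolic Hausdorff measure.
\end{enumerate}

In the rest of this section, $(u,p)$ is a boundary suitable weak solution for which $0$ is an admissible time. We write $u_0=u(\cdot,0)$ and $I=]0,S[$, where $S\leq1$. All balls have centre in $\overline\Omega$ and radius at most $r_\Omega$, and their closures meet $\p\Omega$ only in $\Gamma$. With space-time norms over $\Omega_{x,r}\times I$, define
\begin{gather*}
E(x,r)=\norm{u_0}_{L_2(\Omega_{x,r})}^2,\qquad A(x,r)=\norm{u}_{L_{2,\infty}}^2+\norm{\nabla u}_{L_2}^2,\qquad J(x,r)=\big\lVert|u|^2+|u||\nabla u|\big\rVert_{L_{\frac98,\frac32}},\\
P(x,r)=\norm{p-[p]_{x,r}}_{\frac{27}{16};\Omega_{x,r}},\qquad \Psi(x,r)=A(x,r)+r^{-2}P(x,r)^2 .
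\end{gather*}
For $r\geq1$, interpolation gives $\norm{u}_{L_{m,l}}\leq CA^{1/2}$ whenever $2\leq m\leq6$ and $\frac3m+\frac2l\geq\frac32$. The pairs $(m,l)=(\frac{18}7,6)$ and $(\frac{27}{11},\frac{36}5)$ yield
\begin{equation*}
J\leq CA,\qquad\norm{t^{-\frac18}u}_{L_{\frac{27}{11},3}}\leq CA^{\frac12}.
\end{equation*}
Thus, for $r\geq1$, the local energy inequality gives
\begin{equation}\label{eq:lei}
A(x,r)\leq CE(x,2r)+C\cF(x,r),
\end{equation}
where, with $A$ and $P$ evaluated at $(x,2r)$,
\begin{equation}\label{eq:flux}
\cF(x,r):=\int_I\int_{\Omega_{x,2r}}\frac{|u|^2}{r^2}+\frac{|u|^3+|p-[p]_{x,2r}||u|}{r}\leq C\Big(\frac{A}{r^2}+\frac{A^{\frac32}+PA^{\frac12}}{r}\Big).
\end{equation}

\subsection{Decay of the pressure}

\begin{lemma}\label{lem:pressure}
For $r\geq1$ and $0<\theta\leq1$,
\begin{equation}\label{eq:pdecay}
P(x,\theta r)\leq C\theta^{\frac{11}4}P(x,r)+CJ(x,r)+Cr^{\frac79}A(x,r)^{\frac12}.
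\end{equation}
Consequently, for $1\leq r\leq R$,
\begin{equation}\label{eq:piter}
P(x,r)\leq C\Big(\frac rR\Big)^{\frac83}P(x,R)+C\sup_{r\leq\rho\leq R}\Big(\frac r\rho\Big)^{\frac83}\big(J(x,\rho)+\rho^{\frac79}A(x,\rho)^{\frac12}\big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\theta\leq1/32$. We first truncate the initial data. If $\dist(x,\p\Omega)\geq r/8$, cut $u_0$ off in the shell $r/16<|y-x|<r/8$. Otherwise, cut it off in the half-shell $r/4<|y-\tilde x|<r/2$, where $\tilde x\in\p\Omega$ is nearest to $x$. Correct the divergence in the same shell by (F2). This gives a divergence-free $\tilde u_0\in\mathring W^1_2(\Omega)$ that equals $u_0$ on $\Omega_{x,r/16}$, with $\norm{\tilde u_0}_{L_2}\leq CA^{1/2}$.

Let $(L,\pi_L)$ be the Stokes flow in $\Omega$ with initial data $\tilde u_0$, where $\pi_L$ has mean zero. The semigroup estimates $\norm{\nabla^jL}_{L_2}\leq Ct^{-j/2}A^{1/2}$ ($j\leq2$) and Lemma~\ref{lem:neumann} with $m=2$ give $\norm{\pi_L(\cdot,t)}_{L_3(\Omega)}\leq Ct^{-3/4}A^{1/2}$. Since $t^{\frac18-\frac34}\in L_{3/2}(0,1)$, H{\"o}lder's inequality yields
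\begin{equation*}
\big\lVert|\pi_L|+|L|+|\nabla L|+|u|+|\nabla u|\big\rVert_{\frac{27}{16};\Omega_{x,r}}\leq Cr^{\frac79}A^{\frac12}.
\end{equation*}

Next, let $F=\zeta u\otimes u$, where $\zeta$ is a cut-off between $B(x,r/2)$ and $B(x,r)$. Let $(w,\pi_w)$ be the solution in (F1) with force $-\div F$ and $m=9/8$, where $\pi_w$ has mean zero. Since $S\leq1\leq r$, the functions $F,\nabla F,w,\nabla w,\nabla^2w$ are bounded by $CJ$ in $L_{\frac98,\frac32}$. By Sobolev embedding and Lemma~\ref{lem:neumann} with $m=9/8$,
\begin{equation*}
\big\lVert|\pi_w|+|w|+|\nabla w|\big\rVert_{\frac{27}{16};\Omega}\leq CJ .
\end{equation*}
The remainder $(u-L-w,\ p-[p]_{x,r}-\pi_L-\pi_w)$ satisfies the hypotheses of Lemma~\ref{lem:stokes} on $\Omega_{x,r/16}$. This proves~\eqref{eq:pdecay}. Iterating it with a fixed small $\theta$ gives~\eqref{eq:piter}, because $\frac83<\frac{11}4$.
\end{proof}

\subsection{Propagation to smaller scales}

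\begin{pro}\label{pro:propagate}
There are $\epsilon_0,r_0>0$ with the following property. Let $r_0\leq r\leq R$. If $\Psi(x,R)\leq\epsilon_0R^2$ and $E(x,\rho)\leq\epsilon_0\rho^2$ for $r\leq\rho\leq R$, then
\begin{equation*}
\Psi(x,r)\leq C\Big(\frac rR\Big)^3\Psi(x,R)+C\sup_{r\leq\rho\leq R}\Big(\frac r\rho\Big)^2E(x,\rho).
\end{equation*}
\end{pro}

\begin{proof}
We omit $x$. Let $0<\theta<1/4$, $\Pi(\rho)=\rho^{-2}P(\rho)^2$, and $\Phi=A+\theta^{-4}\Pi$. For $\rho\geq1/\theta$, the estimates \eqref{eq:lei}--\eqref{eq:pdecay} give, with unmarked quantities evaluated at $\rho$,
\begin{align*}
\Pi(\theta\rho)+\Pi(2\theta\rho)&\leq C\theta^{\frac72}\Pi+C_\theta(\rho^{-2}A+\rho^{-\frac49})A,\\
A(\theta\rho)&\leq CE+C_\theta(\rho^{-2}+\rho^{-1}A^{\frac12})A+C\,\Pi(2\theta\rho)^{\frac12}A^{\frac12}.
\end{align*}
Since $(\Pi A)^{1/2}\leq\theta^2\Phi$, it follows that
\begin{equation*}
\Phi(\theta\rho)\leq CE+\big[C\theta^{\frac72}+C_\theta(\rho^{-\frac29}+\rho^{-1}\Phi^{\frac12}+\rho^{-2}\Phi)\big]\Phi .
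\end{equation*}
Fix $\theta$, and then $\epsilon$ and $r_0$, so that the bracket is at most $\theta^3$ when $\rho\geq r_0$ and $\Phi(\rho)\leq\epsilon\rho^2$. If $\epsilon_0$ is small, the last inequality holds at $\rho=R$ and passes from $\rho$ to $\theta\rho$. Hence $\Phi(\theta\rho)\leq\theta^3\Phi(\rho)+CE(\rho)$ for all $\rho=\theta^jR\geq r$, and we iterate.
\end{proof}

\subsection{$\epsilon$-regularity with a large pressure}

The next lemma is a quantitative form of a standard argument; compare~\cite{Ser05} and~\cite[Appendix~A]{AB}.

\begin{lemma}\label{lem:eps}
There is an absolute constant $a\geq1$ such that the following holds for large $N$. Let $z=(x,t)$ and $1/N\leq\sigma\leq1/4$, with $x\in\Gamma$ or $B(x,\sigma)\subset\Omega$. Suppose that
\begin{equation*}
\norm{p-[p]_{x,\sigma}}_{L_{\frac{27}{16},\frac32}(Q(z,\sigma))}\leq N,\qquad\int_{Q(z,\sigma)}|u|^3\leq N^{-a}.
\end{equation*}
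Then $|u|\leq N^a$ on $Q(z,N^{-a})$. In the interior case, we also have
\begin{equation}\label{eq:quiet}
\sum_{j\leq3}|\nabla^ju|\leq1
\end{equation}
on $Q(z,N^{-a})$.
\end{lemma}

\begin{proof}
Rescale so that $\sigma=4$. This replaces $N$ by a fixed power of itself, which we still call $N$, and the integral of $|u|^3$ by some $\kappa$. The local energy inequality gives
\begin{equation*}
\norm{u}^2_{L_{2,\infty}(Q(z,1))}+\norm{\nabla u}^2_{L_2(Q(z,1))}\leq CN\kappa^{\frac13}=:\delta^2 .
\end{equation*}
By choosing $a$ large, we can make $\delta$ smaller than any prescribed power of $1/N$. Apply~\eqref{eq:pdecay} with $r=1$ and $\theta=1/N$, starting from an admissible time in $]t-1,t-\frac12[$. We obtain
\begin{equation*}
\theta^{-2}\int_{Q(z,\theta)}|u|^3+|p-[p]_{x,\theta}|^{\frac32}\leq N^2\kappa+CN^2(N^{-\frac74}+\delta)^{\frac32}\leq CN^{-\frac58}.
\end{equation*}
By (F3), $|u|\leq CN$ on $Q(z,c/N)$, and in the interior case $|\nabla^ju|\leq CN^{1+j}$ there for $j\leq4$. At each time, interpolate between these bounds and $\norm{u(\cdot,t)}_{L_2}\leq\delta$. The derivatives of order at most three are then smaller than any prescribed power of $1/N$. Undoing the scaling completes the proof.
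\end{proof}

\section{The trace of a singularity at one scale}\label{sec:trace}

Given an admissible time $t$, we write $\lambda=\lambda(t)=\sqrt{T^*-t}$ and rescale:
\begin{equation}\label{eq:rescale}
u(y,s)=\lambda v(x^*+\lambda y,t+\lambda^2s),\qquad p(y,s)=\lambda^2q(x^*+\lambda y,t+\lambda^2s),\qquad 0\leq s\leq1 .
\end{equation}
When working with $u$, we still write $\Omega$ for the rescaled domain, and $S=1$ unless stated otherwise. For $G\subset\Omega$, define the scale-invariant quantities
\begin{equation*}
\cN(t;G)=\int_G\min\Big\{|v(x,t)|^3,\frac{|v(x,t)|^2}{\lambda}\Big\}dx,\qquad \cD(t;G)=\sup_{0<h\leq1/\lambda}h\int_{G\cap\{|v(\cdot,t)|>h\}}|v(x,t)|^2dx .
\end{equation*}
Then
\begin{equation*}
\cD(t;G)\leq\cN(t;G)\leq\norm{v(\cdot,t)}_{L_3(G)}^3,\qquad\cD(t;G)\leq3\norm{v(\cdot,t)}^3_{L_3^\weak(G)}.
\end{equation*}
In the rescaled variables, $\cD(t;G)\leq M$ says that
\begin{equation}\label{eq:distribution}
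\int_{G\cap\{|u_0|>\epsilon\}}|u_0|^2\leq M/\epsilon\quad\text{for }0<\epsilon\leq1 .
\end{equation}
Taking $\epsilon=1/r$, we see that~\eqref{eq:distribution} implies
\begin{equation}\label{eq:morrey}
E(x,r)\leq CMr\quad\text{whenever }r\geq1\text{ and }\Omega_{x,r}\subset G .
\end{equation}

Let $k$ be a large absolute constant, fixed in the proof below, and set $\Lambda=M^k$. Let $\epsilon_1$ be a small multiple of $\epsilon_0$.

\begin{definition}\label{def:controlled}
An admissible time $t$ is \emph{$M$-controlled} if $\lambda\leq R_0\Lambda^{-4}$, the rescaled solution satisfies $\Psi(0,\Lambda)\leq\epsilon_1\Lambda^2$, and one of the following holds:
\begin{enumerate}[(a)]
\item \eqref{eq:distribution} holds with $G=\Omega_{0,\Lambda}$;
\item $E(x,r)\leq Mr$ for $x\in\overline{\Omega_{0,\Lambda}}$ and $1\leq r\leq\Lambda$, and $|u|\leq M$ on $\Omega_{0,\Lambda}\times]0,\frac12[$.
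\end{enumerate}
\end{definition}

\begin{pro}\label{pro:trace}
Let $u$ be the rescaled solution at an $M$-controlled time. Then one of the following alternatives holds.
\begin{enumerate}[(I)]
\item $|u|\leq\Lambda$ on $Q((0,1),1/\Lambda)$.
\item For every $\bar t\in[1-1/\Lambda,1]$, there is a ball of radius $e^{-\Lambda}$, contained in $\Omega\cap\{1<|x|<\Lambda\}$, on which $e^{-\Lambda}\leq|u(\cdot,\bar t)|\leq1$.
\end{enumerate}
\end{pro}

\begin{proof}
Assume that (I) fails, and fix $\bar t$. In this proof, $t$ denotes the rescaled time. All exponents below are independent of $k$, which is chosen last. Either $B(0,\Lambda)\subset\Omega$ (the interior case), or $0\in\Gamma$ and, after a rotation,
\begin{equation}\label{eq:flat}
\{x_3>\Lambda^{-2}\}\cap B(0,\Lambda)\subset\Omega_{0,\Lambda}\subset\{x_3>-\Lambda^{-2}\}.
\end{equation}

\subsubsection*{Step 1: \emph{A priori} estimates}
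Let $x\in\overline{\Omega_{0,\Lambda/2}}$. Then $\Psi(x,\Lambda/2)\leq C\epsilon_1\Lambda^2$, and $E(x,r)\leq CMr$ for $1\leq r\leq\Lambda/2$. Proposition~\ref{pro:propagate} gives
\begin{equation}\label{eq:apriori}
\Psi(x,r)\leq CMr\quad\text{for }M^2\leq r\leq\Lambda^{\frac12}.
\end{equation}
In particular, $\norm{u}_{L_{10/3}(\Omega_{x,2}\times]0,1[)}\leq M^2$. Also, the pressure hypothesis of Lemma~\ref{lem:eps} holds for any $N\geq M^4$ on cylinders lying above $t=1/8$.

Since (I) fails, Lemma~\ref{lem:eps} shows that the integral of $|u|^3$ over $Q((0,1),\frac14)$ exceeds $M^{-4a}$. The times after $\bar t$ contribute at most $CM^6\Lambda^{-1/10}$. Hence
\begin{equation}\label{eq:origin}
\int_{1/2}^{\bar t}\int_{\Omega_{0,2}}|u|^3\geq M^{-5a}.
\end{equation}

\subsubsection*{Step 2: Points of concentration}
For $\frac14\leq s\leq\frac12$, let $\cK_s$ consist of the origin and all $y\in\mathbb Z^3$, with $y_3\geq3$ and $|y|\leq\Lambda/4$, for which~\eqref{eq:quiet} fails on $B(y,1)\times]s,\bar t[$. These sets decrease with $s$. We claim that there are $N=M^{O(1)}$, which we may take at least $M^6$, and $s\in[\frac14,\frac12-\frac1N]$ such that
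\begin{equation}\label{eq:concentration}
\int_{s+1/N}^{\bar t}\int_{\Omega_{y,2}}|u|^3\geq\frac1N\quad\text{for all }y\in\cK_s .
\end{equation}
For $y=0$, this follows from~\eqref{eq:origin}.

\emph{Case (a).} By Lemma~\ref{lem:eps}, there is $\kappa=M^{-O(1)}$ such that $A(y,2)\geq\kappa$ for every non-zero $y\in\cK_{1/4}$. Set $L=M^4/\kappa$. By~\eqref{eq:apriori} and Proposition~\ref{pro:propagate},
\begin{equation*}
\kappa\leq\Psi(y,M^2)\leq CM^7L^{-2}+CE(y,L),
\end{equation*}
so $E(y,L)\geq c\kappa$. Let $\epsilon^2$ be a small multiple of $\kappa L^{-3}$. Then the integral of $|u_0|^2$ over $\Omega_{y,L}\cap\{|u_0|>\epsilon\}$ is at least $c\kappa/2$. The balls $B(y,L)$ overlap at most $CL^3$ times, so~\eqref{eq:distribution} gives $\#\cK_{1/4}\leq N_1=M^{O(1)}$, where we take $N_1$ to be an integer.

Let $\sigma=1/(4N_1)$. Among the nested sets $\cK_{1/4+i\sigma}$, $0\leq i\leq N_1$, two consecutive ones coincide, say $\cK_s=\cK_{s+\sigma}$. For a non-zero $y$ in this set,~\eqref{eq:quiet} fails on $B(y,1)\times]s+\sigma,\bar t[$. Lemma~\ref{lem:eps}, applied to cylinders of radius $\sigma/2$, shows that the integral of $|u|^3$ over $B(y,2)\times]s+\sigma/2,\bar t[$ is at least $M^{-O(1)}$. This gives~\eqref{eq:concentration}.

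\emph{Case (b).} Take $s=1/4$. Let $y\neq0$ be one of the lattice points above, and suppose that the integral of $|u|^3$ over $B(y,2)\times]\frac14+\sigma,\bar t[$ is at most $\sigma^2$. We show that $y\notin\cK_{1/4}$ if $\sigma$ is a large fixed power of $1/M$.

Lemma~\ref{lem:eps} gives~\eqref{eq:quiet} on $B(y,1)\times]\frac13,\bar t[$. On $B(y,\frac32)\times[\frac14,\frac25]$, Serrin's interior estimates for bounded solutions~\cite{Serrin} and~\eqref{eq:apriori} give $|\nabla^ju|\leq M^{O(1)}$ for $j\leq4$. From $-\Delta p=\p_iu_j\p_ju_i$ and~\eqref{eq:apriori}, we deduce that $\nabla p$ and $\p_tu$ are bounded by $M^{O(1)}$ in $L_{3/2}(B(y,1)\times]\frac14,\frac25[)$. For $t\in[\frac14,\frac13]$, compare $u(\cdot,t)$ with its average over $]t+\sigma,t+2\sigma[$ to obtain
\begin{equation*}
\norm{u(\cdot,t)}_{L_{3/2}(B(y,1))}\leq M^{O(1)}\sigma^{\frac13}.
\end{equation*}
Interpolation gives~\eqref{eq:quiet} at these times too. This proves~\eqref{eq:concentration}.

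\subsubsection*{Step 3: A regular ball touching a point of concentration}
With $\beta$ as in Lemma~\ref{lem:carleman}, set
\begin{equation*}
\ell=N^{15},\qquad R=\ell/\beta,\qquad\eta=\ell^{-5},\qquad\rho=\ell^{-40},\qquad D=\ell^{100}.
\end{equation*}
We now fix $k$ so that $\Lambda\geq D^7$ and the preceding steps are valid.

By~\eqref{eq:apriori} and~\eqref{eq:concentration}, the ball $B(0,2D^3)$ contains at most $CN(MD^3)^{3/2}$ points of $\cK_s$. Their $(D+4)$-neighbourhoods have total volume at most $CNM^{3/2}D^{15/2}$, which is much less than $D^9$. Hence the convex set $\{|x|\leq D^3,\ x_3\geq D+4\}$ contains a point at distance greater than $D+4$ from $\cK_s$. Move this point along a segment to $(D+4)e_3$. Since $0\in\cK_s$, we find $\xi$ and $y\in\cK_s$ with
\begin{equation*}
|\xi|\leq D^3,\qquad\xi_3\geq D+4,\qquad|\xi-y|=\dist(\xi,\cK_s)=D+4 .
\end{equation*}
Every point of $B(\xi,D)$ is within distance $1$ of a lattice point that has third coordinate at least $3$ and is not in $\cK_s$. Therefore~\eqref{eq:quiet} holds on $B(\xi,D)\times]s,\bar t[$, and by continuity also at the time $\bar t$.

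\subsubsection*{Step 4: Backward uniqueness}
Let $\omega=\curl u$, so that $|\p_t\omega-\Delta\omega|\leq|u||\nabla\omega|+|\nabla u||\omega|$. Suppose, for contradiction, that
\begin{equation}\label{eq:contra}
|\omega(\cdot,\bar t)|\leq e^{-D^3}\quad\text{on }B(\xi,D).
\end{equation}
Reverse time and rescale $[s,\bar t]$ to $[0,1]$. Lemma~\ref{lem:carleman} with $b=0$ applies to a small constant multiple of $\omega$ and gives
\begin{equation}\label{eq:smallball}
|\omega|\leq CD^3e^{-cD/N}\quad\text{on }B(\xi,D-1)\times[s+1/N,\bar t].
\end{equation}

\subsubsection*{Step 5: Unique continuation}
We extend this smallness to most of $\Omega_{y,\ell}\times[s+1/N,\bar t]$. Let $x\in\Omega_{y,\ell}$, and assume $x_3\geq4\eta$ in the boundary case. Set
\begin{equation*}
e=\frac{\xi-y}{D+4},\qquad\xi_x=x+(R-\eta)e .
\end{equation*}
Then $x$ lies at depth $\eta$ in $B(\xi_x,R)\subset B(y,3R)$. Since $|\xi_x-\xi|\leq D+4-R+\ell+\eta$ and $2\beta R=2\ell$,
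\begin{equation}\label{eq:core}
B(\xi_x,(1-2\beta)R)\subset B(\xi,D-1).
\end{equation}
In the boundary case, $1-e\cdot e_3\leq y_3/D\leq(x_3+\ell)/D$. The lowest point of $B(\xi_x,R)$ therefore has height at least
\begin{equation*}
x_3-\eta-R(x_3+\ell)/D\geq\eta/2 .
\end{equation*}
By~\eqref{eq:flat}, the $K_*\rho$-neighbourhood of $B(\xi_x,R)$ lies in $\Omega_{y,4R}$ in both cases.

Next, we select epochs of regularity, following Leray and Tao. Let
\begin{equation*}
f(t)=\norm{u(\cdot,t)}^3_{L_{10/3}(\Omega_{y,4R})}+\norm{p(\cdot,t)-[p]_{y,4R}}^{3/2}_{L_{27/16}(\Omega_{y,4R})}.
\end{equation*}
By~\eqref{eq:apriori}, $\int_{1/8}^1f\leq\ell^3$. Call $t'\in[s+1/N,\bar t]$ \emph{good} if $\int_{t'-K_*^2\rho^2}^{t'}f\leq c_0\rho^{17/10}$, where $c_0$ is a small constant. By the Fubini and Chebyshev inequalities, the remaining times have measure at most $C\rho^{3/10}\ell^3=C\ell^{-9}$.

If $t'$ is good, H{\"o}lder's inequality in space gains a factor $C\rho^{3/10}$, so (F3) applies at $(x',t')$ for every $x'\in B(\xi_x,R)$. Thus
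\begin{equation*}
w(x',\tau)=c\rho^2\omega(\xi_x+\rho x',t'-\rho^2\tau)
\end{equation*}
satisfies the differential inequality and the upper bounds of Lemma~\ref{lem:carleman} on the ball of radius $R/\rho$. The smallness condition with $b=\beta$ follows from~\eqref{eq:smallball} and~\eqref{eq:core}, because $D/N\geq\ell^{99}$ and $(R/\rho)^2\leq C\ell^{82}$. Evaluating at $\tau=1/2$, we obtain
\begin{equation*}
|\omega(x,t'-\rho^2/2)|\leq C\rho^{-2}(R/\rho)^3e^{-c\eta R/\rho^2}\leq\rho .
\end{equation*}
Consequently, $|\omega|\leq\rho$ on $\Omega_{y,\ell}\times[s+1/N,\bar t]$ outside a set of measure $C(\ell^3\ell^{-9}+\ell^2\eta)\leq C\ell^{-3}$. On that set we use $\norm{\nabla u}_{L_2}^2\leq CM\ell$. This gives
\begin{equation}\label{eq:smallvort}
\int_{s+1/N}^{\bar t}\int_{\Omega_{y,\ell}}|\omega|\leq CM^{\frac12}\ell^{-1}.
\end{equation}

\subsubsection*{Step 6: Conclusion}
Extend $u$ by zero outside $\Omega$. By the no-slip condition, the extension is divergence free and belongs to $W^1_2(B(y,\ell))$ at almost every time. Let $\zeta$ be a cut-off between $B(y,\ell/2)$ and $B(y,\ell)$. Representing $\zeta u$ by its curl and divergence gives
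\begin{equation*}
|\zeta u|\leq C|x|^{-2}\ast\big(|\zeta\omega|+|\nabla\zeta||u|\big).
\end{equation*}
Together with~\eqref{eq:apriori} and~\eqref{eq:smallvort}, this yields
\begin{equation*}
\int_{s+1/N}^{\bar t}\int_{\Omega_{y,2}}|u|\leq CM^{\frac12}\ell^{-1}+C\ell^{-3}\int_0^1\!\!\int_{\Omega_{y,\ell}}|u|\leq CM^{\frac12}\ell^{-1}.
\end{equation*}
Interpolating with the $L_{10/3}$ bound from Step~1, we find that the integral in~\eqref{eq:concentration} is at most $CM^6\ell^{-1/7}\leq CN^{-8/7}$. This is a contradiction, so~\eqref{eq:contra} is false.

Since~\eqref{eq:quiet} holds on $B(\xi,D)$ at the time $\bar t$, interpolation shows that the supremum of $|u(\cdot,\bar t)|$ on this ball is at least $ce^{-2D^3}$. By the gradient bound, $|u(\cdot,\bar t)|$ is at least half of this value on a ball of radius $c'e^{-2D^3}$ inside $B(\xi,D)$. This proves (II).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

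\subsection{Controlled times}

Let $\bar R=R_0/\lambda$. By scaling and H{\"o}lder's inequality, the rescaled solution~\eqref{eq:rescale} satisfies
\begin{equation}\label{eq:top}
A(x,r)\leq\cE/\lambda,\qquad P(x,r)\leq Cr^{\frac19}\cE/\lambda\qquad\text{whenever }B(x,r)\subset B(0,\bar R),
\end{equation}
provided $\lambda\leq R_0$.

\begin{lemma}[Centred bounds]\label{lem:centred}
There is $\lambda_0>0$, depending on $v$ but not on $M$, such that an admissible time $t$ is $M$-controlled in each of the following situations:
\begin{enumerate}
\item $\cE\leq MR_0$, $\lambda\leq R_0\Lambda^{-4}$, and $\cD(t;\Omega_{x^*,R_0})\leq M$;
\item $\lambda\leq\min(\lambda_0,\Lambda^{-8})$ and $\cD(t;\Omega_{x^*,\sqrt\lambda})\leq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the bound on $\Psi(0,\Lambda)$ needs proof. In the first situation,~\eqref{eq:top} gives $\Psi(0,\bar R)\leq CM^2\bar R$. By~\eqref{eq:morrey} and Proposition~\ref{pro:propagate}, $\Psi(0,\Lambda)\leq CM\Lambda\leq\epsilon_1\Lambda^2$.

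In the second, let $R=\lambda^{-1/2}$, and let $o(\cdot)$ refer to $\lambda\to0$, uniformly in $M$. We have $A(0,\bar R)\leq\cE R^2$. If $\frac3m+\frac2l=\frac32$, $m\leq 6$, and $l<\infty$, then
\begin{equation*}
\norm{u}_{L_{m,l}(\Omega_{0,\bar R}\times]0,1[)}=R\norm{v}_{L_{m,l}(\Omega_{x^*,R_0}\times]t,T^*[)}=o(R).
\end{equation*}
Hence $J(0,\bar R)=o(R^2)$ and $\norm{u}^3_{L_3}=o(R^3)$. By~\eqref{eq:piter} and~\eqref{eq:top},
\begin{equation*}
P(0,R)\leq C(v)\lambda^{\frac43-\frac{10}9}+o(R^2)+C(v)R^{\frac{16}9}=o(R^2).
\end{equation*}
Thus $\cF(0,R/2)=o(R^2)$, and $E(0,R)\leq CMR=o(R^2)$ by~\eqref{eq:morrey}. So $\Psi(0,R/2)=o(R^2)$ by~\eqref{eq:lei}. Proposition~\ref{pro:propagate} gives $\Psi(0,\Lambda)\leq o(1)\Lambda^2+CM\Lambda$, as required.
\end{proof}

The next lemma localises the uniformly local energy estimates of~\cite{LR,MMP}. It uses a regular shell, as in~\cite{NP,AB}. Its second case shows that the first bound in~\eqref{eq:typeI} controls the scaled energy. This was known in the interior and near a flat boundary; see~\cite{SZ,BP20}.

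\begin{lemma}[Uniformly local bounds]\label{lem:uloc}
Given $R>0$, there are $\bar\rho\in]0,R[$ and $\lambda_0>0$, depending on $v$ and $R$ only, with the following property. Let $t$ be admissible, $\lambda\leq\lambda_0$, and $r\leq\lambda^{-1/4}$. Assume that $E(x,r)\leq\alpha$ for all $x\in\overline\Omega\cap B(0,R/\lambda)$, where either
\begin{enumerate}
\item $r=\Lambda$ and $\alpha=M^2\Lambda$, or
\item $r=M^{10}$, $\alpha=5M^2r^3$, and $|u(\cdot,s)|\leq M(1-s)^{-1/2}$ on $\Omega_{0,R/\lambda}$.
\end{enumerate}
Then $A(x,r)\leq C\alpha$ for all $x\in X:=\overline{\Omega_{0,\bar\rho/\lambda}}$. In the first case, also $\Psi(0,\Lambda)\leq\epsilon_1\Lambda^2$.
\end{lemma}

\begin{proof}
By (F4) and compactness, there are $\bar\rho,d>0$, with $\bar\rho+2d<\min(R,R_0)$, such that $v$ is bounded on $\Omega\cap\{\,||x-x^*|-\bar\rho|<2d\,\}$ for times near $T^*$. On the rescaled shell, $|u|\leq C(v)\lambda$. If $\bar\rho\leq\lambda|x|\leq\bar\rho+d$ and $\lambda_0$ is small, then~\eqref{eq:lei} gives
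\begin{equation}\label{eq:collar}
A(x,r)\leq C(v)\Big(\lambda^2r^3+r^{\frac13}\norm{q}_{L_{\frac95,\frac32}(\Omega_{x^*,R_0}\times]t,T^*[)}\Big)\leq r\leq\alpha .
\end{equation}

Let $\cF_*(S)=\sup_{x\in X}\cF(x,r)$, computed on $I=]0,S[$. This function is continuous in $S$ and vanishes at $S=0$. Suppose that $\cF_*(S)\leq\alpha$. By~\eqref{eq:lei} and~\eqref{eq:collar}, $A(x,r)\leq C\alpha$ for all centres with $\lambda|x|\leq\bar\rho+d$. On each such ball,
\begin{equation*}
J\leq Cj,\qquad\norm{s^{-\frac18}u}_{L_{\frac{27}{11},3}}\leq Cj',\qquad\norm{u}_{L_3}^3\leq Cj''.
\end{equation*}
In the first case, we take $(j,j',j'')=(\alpha,\alpha^{1/2},\alpha^{3/2})$. In the second, interpolation between $L_2$ and $L_\infty$ in space allows $(j,j',j'')=(M^{2/9}\alpha^{8/9},M^{5/27}\alpha^{11/27},M\alpha)$.

For $x\in X$ and $r\leq\rho\leq d/\lambda$, cover $\Omega_{x,\rho}$ by $C(\rho/r)^3$ such balls. Using Minkowski's inequality for $J$ (note that $\frac32\geq\frac98$), we obtain
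\begin{equation*}
A(x,\rho)\leq C(\rho/r)^3\alpha,\qquad J(x,\rho)\leq C(\rho/r)^{\frac83}j .
\end{equation*}
Apply~\eqref{eq:piter} with outer radius $d/\lambda$. By~\eqref{eq:top}, its first term is at most $C(v)\lambda^{2-10/9}\leq1$. Hence $P(x,2r)\leq C(j+r^{7/9}\alpha^{1/2})$, and
\begin{equation*}
\cF_*(S)\leq C\big(r^{-2}\alpha+r^{-1}j''+r^{-1}(j+r^{\frac79}\alpha^{\frac12})j'\big).
\end{equation*}
The right-hand side is at most $C\alpha(\Lambda^{-2/9}+M\Lambda^{-1/2})$ in the first case, and at most $C\alpha Mr^{-1/9}=C\alpha M^{-1/9}$ in the second. In both, $\cF_*(S)\leq\alpha/2$. By continuity, $\cF_*(1)\leq\alpha$, so the bounds on $A$ and $P$ hold with $S=1$. In the first case they give $\Psi(0,\Lambda)\leq CM^2\Lambda\leq\epsilon_1\Lambda^2$.
\end{proof}

\subsection{Summing over scales}

\begin{lemma}\label{lem:sum}
Let $t_1,\dots,t_n$ be $M$-controlled, and write $\lambda_j=\lambda(t_j)$. Suppose that $\lambda_{j+1}^2\leq\lambda_j^2/2$, $n\geq e^{8\Lambda}$, and $\cN(t_n;\Omega_{x^*,\Lambda\lambda_1})\leq M$. Then $|v|\leq\Lambda/\lambda_n$ on $Q(z^*,\lambda_n/\Lambda)$.
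\end{lemma}

\begin{proof}
Otherwise, alternative (I) of Proposition~\ref{pro:trace} fails at every $t_j$. Let $m=\lceil2\log_2\Lambda\rceil$, so that $\lambda_{j+m}\leq\lambda_j/\Lambda$. For $j=1,1+m,1+2m,\dots$ up to $n-m$, apply (II) with $\bar t$ corresponding to $t_n$. The resulting balls lie in the disjoint annuli $\{\lambda_j<|x-x^*|<\Lambda\lambda_j\}$. On each of them, $|v(\cdot,t_n)|\leq1/\lambda_j\leq1/\lambda_n$, and the integral of $|v(\cdot,t_n)|^3$ is at least $e^{-6\Lambda}$. Hence $\cN(t_n;\Omega_{x^*,\Lambda\lambda_1})\geq(n/m-1)e^{-6\Lambda}>M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
Replace $M$ by $M^3$, so that $\cN(t_j;\Omega_{x^*,R_0})\leq M$. Discard the first $C\log\Lambda$ times. The others satisfy $\lambda_j\leq R_0\Lambda^{-4}$ and are $M$-controlled by Lemma~\ref{lem:centred}. Now apply Lemma~\ref{lem:sum}.
\end{proof}

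\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (i) fails, the $L_3(\Omega_{x^*,R})$ norm is bounded along a sequence of admissible times tending to $T^*$. Take $R_0\leq R$ and pass to a subsequence. Theorem~\ref{thm:slices} then shows that $z^*$ is not singular, a contradiction.

For (ii) and (iii), let $I_j=[T^*-2^{-j},T^*-2^{-j-1}[$. Given a large integer $W$, set $M=(\log W)^{1/(2k)}$, so that $e^{8\Lambda}\leq\sqrt W$. We claim:

\smallskip
\noindent $(\ast)$ \emph{Among any $W$ consecutive intervals $I_j$, at most $3\sqrt W$ contain an $M$-controlled time $t$ with $\cN(t;\Omega_{x^*,2^W\lambda(t)})\leq M$.}
\smallskip

\noindent Otherwise, choose such times from every other one of these intervals. They satisfy $\Lambda\lambda_1\leq\Lambda2^{W/2}\lambda_n\leq2^W\lambda_n$, and Lemma~\ref{lem:sum} contradicts the singularity of $z^*$.

To prove (ii), consider $t\in I_j$ with $4W\leq j<5W$. Then $2^W\lambda\leq\sqrt\lambda$. If $t$ is admissible and $\cN(t;\Omega_{x^*,\sqrt\lambda})\leq M$, then $t$ is $M$-controlled by Lemma~\ref{lem:centred}. By $(\ast)$,
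\begin{equation}\label{eq:Nrate}
\cN(t;\Omega_{x^*,\sqrt\lambda})\geq\Big(\log\log\frac1{T^*-t}\Big)^{\frac1{3k}}
\end{equation}
at all admissible times in these intervals, except in at most $3\sqrt W$ of them. Summing over a geometric sequence of values of $W$, we see that $O(\sqrt J)$ of the intervals with $j\leq J$ are exceptional. Their union with the non-admissible times is sparse. This proves (ii) with $c=1/(9k)$.

To prove (iii), let $W=2^l$ with $l$ large, and consider the time interval on which $2^W\leq K(t)<2^{2W}$. There $\Lambda\leq2^W\leq\lambda^{-1/2}$, and also $\Lambda\leq\lambda^{-1/8}$. If the inequality in (iii) fails at an admissible time $t$ in this interval, then
\begin{equation*}
\sup_{|x-x^*|<R}\cN(t;\Omega_{x,2^W\lambda})\leq M .
\end{equation*}
By~\eqref{eq:morrey} and the first case of Lemma~\ref{lem:uloc}, $t$ is $M$-controlled. Let $n_l$ be the number of intervals $I_j$, $j\leq J$, that this time interval meets. By $(\ast)$, at most $3(n_l2^{-l/2}+2^{l/2})$ of them contain such a time. Only values with $2^l\leq J$ occur, and $\sum_ln_l\leq J+O(\log J)$. The finitely many small values of $l$ contribute $O(1)$, since $K\to\infty$. Thus $o(J)$ intervals are exceptional.
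\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orlicz}]
Let $\phi(h)=(\log\log(e^e+h))^c$ with $c=1/(9k)$. Both $\phi(h)$ and $h/\phi(h)$ are increasing. Hence
\begin{equation*}
\min\{|v|^3,|v|^2/\lambda\}\leq\phi(1/\lambda)\,|v|^3/\phi(|v|).
\end{equation*}
Integrate and use~\eqref{eq:Nrate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typeI}]
We first show that every admissible time close to $T^*$ is $M'$-controlled, where $M'=M^{33}$. Under the $L_3^\weak$ bound, this follows from Lemma~\ref{lem:centred}.

Under the $L_\infty$ bound, the second case of Lemma~\ref{lem:uloc} applies at every admissible time close to $T^*$. In the original variables, it gives
\begin{equation*}
\int_{\Omega_{x,r}}|v(\cdot,t)|^2\leq M'r\quad\text{for }x\in\overline{\Omega_{x^*,\bar\rho}}\text{ and }\sqrt{T^*-t}\leq r\leq r',
\end{equation*}
for some $r'>0$. Indeed, apply the lemma at an admissible time whose scale $\lambda$ lies in $]r,2r[$. This verifies condition (b) of Definition~\ref{def:controlled} with $M'$ in place of $M$. The bound on $\Psi$ follows from the first case of Lemma~\ref{lem:uloc}, with $\bar\rho$ in place of $R$.

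Now let $\Lambda=(M')^k$, let $r_1$ be small, and suppose that $\Lambda^8\lambda(t)\leq r\leq r_1$. For each $j\geq1$ with $2\Lambda^{2j+1}\lambda(t)\leq r$, choose a controlled time whose scale $\lambda_j$ lies between $\Lambda^{2j}\lambda(t)$ and $2\Lambda^{2j}\lambda(t)$. There are at least $\log(r/\lambda(t))/(4\log\Lambda)$ such indices. Since $z^*$ is singular, alternative (II) of Proposition~\ref{pro:trace} holds for each, and we take $\bar t$ corresponding to $t$. The annuli $\{\lambda_j<|x-x^*|<\Lambda\lambda_j\}$ are disjoint and lie in $B(x^*,r)$. Each contributes at least $e^{-6\Lambda}$ to the integral in~\eqref{eq:log}.
\end{proof}

\begin{remark}
Suppose that $z^*$ is singular and $\norm{v(\cdot,t_j)}_{L_3^\weak(\Omega_{x^*,R})}\leq M$ along admissible times $t_j\uparrow T^*$. Lemma~\ref{lem:centred} and Proposition~\ref{pro:trace} with $\bar t=1$ give
\begin{equation*}
\norm{v(\cdot,T^*)}_{L_3^\weak(\Omega_{x^*,r})}\geq\exp(-M^{O(1)})\quad\text{for every }r>0 .
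\end{equation*}
Thus the constant $\epsilon(\Omega,M)$ in~\cite[Theorem~3.1]{AB} may be taken to be $\exp(-M^{O(1)})$ when $M\geq M_0$.
\end{remark}

\appendix

\section{The Stokes system near the boundary}\label{app:stokes}

Local estimates of the following kind are known; see~\cite{SSS,SV}. We give a proof because we need a time weight and only assume a $C^2$ boundary.

\begin{lemma}\label{lem:stokes}
Let $x\in\overline\Omega$, $r\leq r_\Omega$, and $I=]0,S[$. Let $(h,\pi)\in W^{2,1}_{\frac98,\frac32}\times W^{1,0}_{\frac98,\frac32}$ solve the homogeneous Stokes system in $\Omega_{x,r}\times I$, with $h=0$ at $t=0$ and on $\p\Omega\cap B(x,r)$. Then, for $0<\theta\leq1/2$,
\begin{equation*}
\norm{\pi-[\pi]_{x,\theta r}}_{\frac{27}{16};\Omega_{x,\theta r}}\leq C\theta^{\frac{11}4}\big\lVert|\pi|+|\nabla h|+r^{-1}|h|\big\rVert_{\frac{27}{16};\Omega_{x,r}}.
\end{equation*}
\end{lemma}

\begin{proof}
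Rescale so that $r=1$, and set
\begin{equation*}
Y_m(b)=\big\lVert|\p_th|+|\nabla^2h|+|\nabla\pi|\big\rVert_{m;\Omega_{x,b}},\qquad Z_m(b)=\big\lVert|h|+|\nabla h|+|\pi|\big\rVert_{m;\Omega_{x,b}}.
\end{equation*}
Let $\frac12\leq b'<b\leq1$ and $d=b-b'$. Let $\zeta$ be a cut-off between $B(x,b')$ and $B(x,b)$. The function $g=h\cdot\nabla\zeta$ has zero mean and zero trace on $\Omega_{x,b}$. With $\cB$ as in (F2) for this domain, $(\zeta h-\cB g,\zeta\pi)$ solves the Stokes system in $\Omega$ with zero data and force
\begin{equation*}
\pi\nabla\zeta-2\nabla\zeta\cdot\nabla h-h\Delta\zeta+\Delta\cB g-\cB\p_tg .
\end{equation*}
By (F1), including uniqueness, and (F2), for $m\geq9/8$,
\begin{equation}\label{eq:cutoff}
Y_m(b')\leq Cd^{-2}Z_m(b)+C\norm{\cB\p_tg}_{m;\Omega_{x,b}}.
\end{equation}

First take $m=9/8$. Let $\chi$ vanish within distance $\delta$ of $\p\Omega$ and equal one beyond distance $2\delta$, with $|\nabla\chi|\leq C/\delta$. Using $\p_th=\Delta h-\nabla\pi$ on the support of $\chi$, we write $\p_tg=\div G+g_0$, where $G_i=\chi(\p_ih\cdot\nabla\zeta-\pi\p_i\zeta)$ and
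\begin{equation*}
|g_0|\leq Cd^{-1}(1-\chi)|\p_th|+C\delta^{-1}d^{-2}(|\nabla h|+|\pi|).
\end{equation*}
The kernel bound shows that $\cB$ maps $L_1$ to $L_{9/8}$. Also, $1-\chi$ is supported in a set of measure at most $C\delta$. Hence the last term in~\eqref{eq:cutoff} is at most
\begin{equation*}
Cd^{-1}\delta^{\frac19}Y_{9/8}(b)+C\delta^{-1}d^{-2}Z_{9/8}(1).
\end{equation*}
With $\delta=cd^9$, we obtain $Y_{9/8}(b')\leq\frac12Y_{9/8}(b)+Cd^{-11}Z_{9/8}(1)$. Since $Y_{9/8}(1)<\infty$, the standard iteration lemma~\cite[Lemma~V.3.1]{Gia} gives $Y_{9/8}(3/4)\leq CZ_{9/8}(1)$.

Next, let $m\leq m'<\infty$ with $\frac1{m'}\geq\frac1m-\frac13$. Sobolev embedding and (F2) bound the right-hand side of~\eqref{eq:cutoff}, with exponent $m'$, by $Cd^{-2}(Y_m+Z_m)(b)$. We use this three times, along the exponents $\frac98,\frac95,\frac92,108$. The result is
\begin{equation*}
\norm{\nabla\pi}_{108;\Omega_{x,1/2}}\leq CZ_{9/8}(1)\leq CZ_{27/16}(1).
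\end{equation*}
The Poincar{\'e} and H{\"o}lder inequalities finish the proof, since $1+\frac{16}9-\frac3{108}=\frac{11}4$.
\end{proof}

The next lemma estimates the pressure by duality with the Neumann problem.

\begin{lemma}\label{lem:neumann}
Let $m\in\{9/8,2\}$. Let $(w,\pi)$ be a strong $L_m$ solution of the Stokes system in $\Omega$, with no-slip condition and force $-\div F$, where $F(\cdot,t)\in\mathring W^1_m(\Omega)$. Suppose that $\pi$ has mean zero. Then, at almost every time,
\begin{equation*}
\norm{\pi}_{L_{3m/2}}+\norm{\nabla w}_{L_{3m/2}}\leq C\norm{F}_{L_{3m/2}}+C\norm{\nabla w}_{L_m}^{1-\frac1m}\norm{\nabla^2w}_{L_m}^{\frac1m}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $l$ be the exponent dual to $3m/2$, and let $g\in L_l(\Omega)$ have mean zero. Solve $\Delta\psi=g$ with $\p_n\psi=0$. Then $\norm{\nabla\psi}_{W^1_l}\leq C\norm{g}_{L_l}$. Since $2l/(3-l)=m/(m-1)$, the trace of $\nabla\psi$ is bounded in $L_{m/(m-1)}(\p\Omega)$ by the same quantity. As $\p_tw$ is orthogonal to gradients,
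\begin{equation*}
\int_\Omega\pi g=\int_\Omega(\div F-\Delta w)\cdot\nabla\psi=\int_\Omega(\nabla w-F):\nabla^2\psi-\int_{\p\Omega}\p_nw\cdot\nabla\psi .
\end{equation*}
The Gagliardo-Nirenberg and trace inequalities bound both $\norm{\nabla w}_{L_{3m/2}(\Omega)}$ and $\norm{\nabla w}_{L_m(\p\Omega)}$ by $C\norm{\nabla w}_{L_m}^{1-1/m}\norm{\nabla^2w}_{L_m}^{1/m}$. No lower-order term is needed, because $\nabla w$ has mean zero. The resulting estimate is homogeneous, so its constant is invariant under dilations of $\Omega$.
\end{proof}

\section{A Carleman estimate in a ball}\label{app:carleman}

The following lemma gives backward uniqueness when $b=0$ and unique continuation when $b=\beta$.

\begin{lemma}\label{lem:carleman}
There are absolute constants $\beta\in]0,\frac14[$ and $c,C>0$ with the following property. Let $R\geq2$ and $b\in\{0,\beta\}$. Let $w\colon B(0,R)\times[0,1]\to\R^3$ have bounded second spatial derivatives and satisfy
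\begin{gather*}
|w|+|\nabla w|+|\p_tw|\leq1,\qquad|\p_tw+\Delta w|\leq|w|+|\nabla w|,\\
|w(\cdot,0)|\leq e^{-R^2}\quad\text{on }B(0,(1-2b)R).
\end{gather*}
Then
\begin{equation*}
|w(x,t)|\leq CR^3\exp\big(-c(1-t)(R^2-|x|^2)\big)
\end{equation*}
for $|x|<R$ and $t\in[\frac14,1]$. If $b=0$, this holds for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
Write $L=\p_t+\Delta$. We use the following inequality~\cite[Lemma~4.1]{Tao}, which goes back to~\cite{ESS}. If $g$ is smooth, $F=\p_tg-\Delta g-|\nabla g|^2$, and $W$ is smooth with compact support in space, then
\begin{equation}\label{eq:tao}
\frac{d}{dt}\int\Big(|\nabla W|^2+\frac F2|W|^2\Big)e^g\geq\int\Big(\frac{LF}2|W|^2+2\nabla^2g(\nabla W,\nabla W)-\frac12|LW|^2\Big)e^g .
\end{equation}
By density, its integrated form holds for $W\in W^{2,1}_2$ with compact support in space.

Fix a smooth $h\geq0$ with $h(0)=1$ and $h=0$ on $[\frac14,1]$. Set
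\begin{equation*}
a(t)=\tfrac14(e^{-4t}-e^{-4}),\qquad g=a(t)(R^2-|x|^2)-bR^2h(t)+2t .
\end{equation*}
Then $\nabla^2g=-2a\,\mathrm{Id}$ and $F=a'(R^2-|x|^2)-4a^2|x|^2+6a+2-bR^2h'$. A computation gives
\begin{equation*}
LF+3F=(a''+3a')(R^2-|x|^2)+4a(-2a'-3a)|x|^2+6a(3-4a)+6-bR^2(h''+3h').
\end{equation*}
We have $0\leq4a\leq1$, $a''+3a'=e^{-4t}$, and $-2a'-3a\geq e^{-4t}$. For $|x|\leq R$, the first two terms therefore sum to at least $4ae^{-4t}R^2$. On the support of $h$, this is at least $cR^2$. Hence $LF+3F\geq6$ if $\beta$ is small.

Let $H(t)$ be $e^{3t}$ times the integral on the left of~\eqref{eq:tao}. It follows that
\begin{equation}\label{eq:monotone}
H'\geq e^{3t}\int\Big(3|W|^2+2|\nabla W|^2-\frac12|LW|^2\Big)e^g .
\end{equation}
Take $W=\zeta w$, where $\zeta$ is a cut-off between $B(0,R-1/R)$ and $B(0,R)$. In the smaller ball, the integrand in~\eqref{eq:monotone} is at least $2|w|^2e^g$. In the remaining layer, $g\leq3$ and $|LW|\leq CR^2$, so the layer contributes at least $-CR^5$.

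Since $g(\cdot,1)=2$ and $|F|\leq CR^2$, we have $H(1)\leq CR^5$. At $t=0$, $g\leq R^2/4$ everywhere and $g\leq0$ for $|x|\geq(1-2b)R$. Thus
\begin{equation*}
-H(0)\leq CR^2\int|W(\cdot,0)|^2e^{g(\cdot,0)}\leq CR^5 .
\end{equation*}
Integrating~\eqref{eq:monotone}, we obtain
\begin{equation*}
\int_0^1\!\!\int_{B(0,R-1/R)}|w|^2e^g\leq CR^5 .
\end{equation*}

The conclusion is trivial for $|x|\geq R-2/R$. Otherwise, let $\delta=|w(x,t)|$. Since $w$ is $1$-Lipschitz and $g$ is $CR^2$-Lipschitz, we have $|w|\geq\delta/2$ and $g\geq g(x,t)-C$ on a subset of the domain of integration of measure $c(\delta R^{-2})^4$. Hence $\delta^6e^{g(x,t)}\leq CR^{13}$. Finally, $a(t)\geq e^{-4}(1-t)$, and $bh(t)=0$ in the stated ranges of $t$.
\end{proof}

\end{document}
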